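\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\newenvironment{assumption}[1]{\begin{itemize}[leftmargin=60pt]\item[\textbf{(#1)}]}{\end{itemize}}
\setlist[enumerate]{label=\textbf{(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

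\title{\textsc{Simple manifolds without strictly convex functions\\ and a priori estimates for quadratic BSDEs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global results on multidimensional quadratic BSDEs usually rest on a BMO estimate given by a Lyapunov function. For the BSDE of martingales on a manifold, this is a strictly convex function. We show that such a function need not exist on a simple Riemannian manifold, where any two points are joined by a unique geodesic. More precisely, every closed Riemannian manifold of large dimension is, after rescaling, a minimal submanifold of a simple manifold with curvature at most $1$ and diameter at most $\pi/2+\e$. The constant $\pi/2$ is optimal. This answers negatively, in all large dimensions, the question from geometric inverse problems of whether simplicity implies the convex foliation condition. We also obtain a simple manifold and a smooth Markovian terminal condition for which the truncated BSDEs are unbounded in BMO and the harmonic map heat flow blows up.
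\end{abstract}

\section{Introduction}

\paragraph{Quadratic BSDEs and a priori estimates}
Let $W$ be a $k$-dimensional Brownian motion. We are interested in the $\R^d$-valued backward stochastic differential equation (BSDE)
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^T f(Y_s,Z_s)\,\dd s-\int_t^T Z_s\,\dd W_s,\qquad 0\leqslant t\leqslant T.
\end{equation}
Lipschitz generators were treated by Pardoux and Peng \cite{PP}, and scalar generators of quadratic growth in $z$ by Kobylanski \cite{Kob}. A quadratic system may have no solution even when $\xi$ is bounded \cite{FdR}. The positive results therefore use either small data \cite{Tev} or a special structure \cite{HT,JZ,Jac,FHT}.

Harter and Richou \cite{HR} isolated the role played by a priori estimates. They truncate the generator at $|z|=M$ and consider the resulting solutions $(Y^M,Z^M)$. If $\xi$ has a bounded Malliavin derivative and the martingales $\int Z^M\dd W$ have a small enough BMO norm, uniformly in $M$, then \eqref{bsde} has a solution with bounded $Z$. The BMO estimate is an assumption of their theorem, and it must come from somewhere else. Its usual source is a Lyapunov function in the sense of Xing and \v Zitkovi\'c \cite{XZ}. Such a function also gives the estimates in the recent work of Wang \cite{Wang}, who solves a two-player game for every bounded terminal condition. One would like to know whether the existence of a Lyapunov function follows from more elementary properties of the equation.

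\paragraph{Martingales on manifolds}
This question has a precise form for the system which describes martingales on a manifold with a prescribed terminal value \cite{Dar}, \cite[Section 2.2.4]{HR}. Here a Lyapunov function is a strictly convex function, and a terminal condition taking two values is reached along a geodesic. The most favourable assumption on this elementary problem is that the manifold is \emph{simple}: its boundary is strictly convex, and any two points are joined by a unique geodesic, which depends smoothly on them.

The existence and uniqueness theorems of Kendall \cite{Ken90}, Picard \cite{Pic}, Darling \cite{Dar} and Harter and Richou all assume some convex function. \'Emery \cite{Eme} conjectured that uniqueness of geodesics provides a convex function of two variables vanishing exactly on the diagonal. Kendall \cite{Ken92} disproved this with a surface. His example leaves open the more basic question, on which the a priori estimate depends:
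\begin{center}
\emph{Does every simple manifold carry a strictly convex function?}
\end{center}
The answer is positive for surfaces, by curve shortening \cite{BGL}. It is also positive when there are no focal points, when the curvature is nonnegative, and in regular geodesic balls; see \cite[Section 2]{PSUZ} and \cite{HKW}.

The same question arises in geometric inverse problems, where the existence of a strictly convex function is called the foliation condition \cite{PSUZ,PSU}. In dimension at least three, this condition gives injectivity of the X-ray transform with matrix weights \cite{PSUZ} and boundary rigidity \cite{SUV}. A positive answer would thus have proved Michel's conjecture that simple manifolds are boundary rigid. To our knowledge the question was open in every dimension $d\geqslant3$.

We show that the answer is negative in all large dimensions, for an open set of simple metrics. The obstruction is a closed minimal submanifold. Its Brownian motion is a martingale which stays in a simple manifold forever without converging. We then show that the a priori estimate itself can fail, for a single smooth terminal condition.

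\paragraph{Our approach}
We start from the positive orthant of a round sphere of large dimension. It is convex and has diameter $\pi/2$, so its geodesics are far from having conjugate points, whatever the dimension. Its convex functions are much more fragile. Indeed, the square root of a product of Bernoulli laws embeds a Euclidean cube isometrically in the orthant, in such a way that second derivatives in orthogonal directions are almost orthogonal. Averaging over $k$ directions then gives a mean curvature of order $k^{-1/2}$.

We cancel this mean curvature by a conformal change $e^{2\psi}$. The main difficulty is to keep the domain convex, because the gradient of $\psi$ has to point outwards on every face of the orthant, and the submanifold lies very close to these faces. We make no attempt to keep $\psi$ small in $C^2$. A lower bound on its Hessian is enough to bound the curvature from above, and such a bound is preserved under maxima. We therefore build $\psi$ as a maximum of explicit functions.

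Several ingredients have precedents. Besson, Courtois and Gallot \cite{BCG} embed hyperbolic spaces minimally in the positive part of a Hilbert sphere. The borderline role of the diameter $\pi/2$ for curvature at most $1$ appears in Balser and Lytchak \cite{BL}. Lytchak and Stadler \cite{LS} use convex conformal factors to preserve upper curvature bounds. The equivariant self-similar ansatz of Section \ref{sec:appl} is classical for the harmonic map flow; see \cite{Fan}.

\paragraph{Structure of the paper}
The rest of this section fixes the notation and the framework. All the results are stated in Section \ref{sec:main}. Section \ref{sec:tools} contains the estimates in the orthant. The embedding theorem is proved in Section \ref{sec:proof}, and its applications in Section \ref{sec:appl}.

\subsection{Notations}

\begin{itemize}[label=$\diamond$,leftmargin=*]
\item \emph{Linear notions --} Euclidean and Hilbert--Schmidt norms are written $|\cdot|$, and Euclidean derivatives $D$, $D^2$, $\partial_i$. The unit sphere of $\R^{d+1}$ is $\Sp$, with round metric $g_0$. The set of its points with positive coordinates is $\Sp_+$. The letters $C,C_0,C_1,C_2$ stand for \emph{absolute} constants: they depend on no dimension and on no manifold. Only $C$ may change from line to line.

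\item \emph{Martingales --} The filtration is the augmented filtration of $W$, and $Z\star W=\int_0^\cdot Z_s\dd W_s$. We have $\|\,|Z|\star W\|_{BMO}^2\geqslant\E\int_0^T|Z_s|^2\dd s$, which is all we need about the BMO norm.

\item \emph{Submanifolds --} Manifolds and metrics are smooth, and closed means compact without boundary. A $C^2$ function is strictly convex if its Riemannian Hessian is positive definite. The second fundamental form of an embedding $\iota$ is written $\nabla\dd\iota$. For a symmetric contravariant tensor $a$ we set $\nabla\dd\iota(a)=\sum a^{jl}\,\nabla\dd\iota(\partial_j,\partial_l)$. For a function $u$ defined near $\Sp$ and a unit vector $v\in T_x\Sp$,
\begin{equation}\label{sphess}
\Hess_{g_0}u(v,v)=D^2u(v,v)-x\cdot Du .
\end{equation}

\item \emph{Conformal changes --} Let $\tilde g=e^{2\psi}g$. The Levi-Civita connections are related by
\begin{equation}\label{conn}
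\tilde\nabla_uv=\nabla_uv+\dd\psi(u)v+\dd\psi(v)u-g(u,v)\nabla\psi .
\end{equation}
For $g$-orthonormal $u,v$, the sectional curvatures satisfy
\begin{equation}\label{curv}
e^{2\psi}\tilde K(u,v)\leqslant K(u,v)-\Hess\psi(u,u)-\Hess\psi(v,v).
\end{equation}
This follows from \cite[Theorem 1.159]{Bes}, the omitted term being $\dd\psi(u)^2+\dd\psi(v)^2-|\nabla\psi|^2\leqslant0$.
\end{itemize}

\subsection{Framework and first assumptions}

\begin{defi}
A compact connected Riemannian manifold with boundary is \emph{simple} if its boundary has a positive definite second fundamental form, the lengths of its geodesics are bounded, and no geodesic has conjugate points.
\end{defi}

We use the following standard facts \cite[Sections 3.7 and 3.8]{PSU}.

\begin{prop}\label{simple}
A simple manifold is diffeomorphic to a closed ball. Any two of its points are joined by a unique geodesic, which is minimizing and depends smoothly on them. Simplicity is an open condition on the metric in the $C^2$ topology.
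\end{prop}

Our examples will satisfy a quantitative form of simplicity.

\begin{assumption}{HS,$\e$}
$(\M,g)$ is simple, its sectional curvature is at most $1$, and its diameter is at most $\pi/2+\e$.
\end{assumption}

We identify a simple manifold $\M$ of dimension $d$ with a closed ball of $\R^d$, and we extend its metric to $\R^d$ so that it is Euclidean outside a compact set. Let $\Gamma$ denote the Christoffel symbols. An It\^o process $Y$ is a martingale for the Levi-Civita connection exactly when it has the dynamics \eqref{bsde} with
\begin{equation}\label{gen}
f(y,z)=\frac12\sum_{l=1}^k\Gamma(y)\big(z^{(:,l)},z^{(:,l)}\big),
\end{equation}
where $z^{(:,l)}$ is the $l$th column of $z$. Since $\Gamma$ is smooth and compactly supported, $f$ satisfies the local Lipschitz assumption (H) of \cite{HR}. A \emph{Lyapunov function} on $\M$ is a function $F\in C^2(\M)$ such that
\[
\frac12\sum_{l=1}^kD^2F(y)\big(z^{(:,l)},z^{(:,l)}\big)-DF(y)\cdot f(y,z)\geqslant|z|^2,\qquad y\in\M,\ z\in\R^{d\times k}.
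\]
The left-hand side equals $\frac12\sum_l\Hess_gF(z^{(:,l)},z^{(:,l)})$. So $\M$ has a Lyapunov function if and only if it has a strictly convex function.

For $M>0$, let $\rho^M$ be a bounded Lipschitz map of $\R^{d\times k}$ into itself which is the identity on the ball of radius $M$. By \cite{PP}, for bounded $\xi$ the Lipschitz BSDE
\begin{equation}\label{trunc}
Y^M_t=\xi+\int_t^Tf\big(Y^M_s,\rho^M(Z^M_s)\big)\dd s-\int_t^TZ^M_s\,\dd W_s
\end{equation}
has a unique square integrable solution, on $[0,T]$ and on every interval $[t_0,T]$.

Finally, the diffusions that we transplant into simple manifolds are described by their normalized covariance.

\begin{assumption}{HN,$\delta$}
$(N,h)$ is a closed Riemannian manifold, and $a$ is a smooth field of symmetric nonnegative contravariant $2$-tensors on $N$ with $\tr_ha=1$ and $|a|_h\leqslant\delta$.
\end{assumption}

The basic example is $a=h^{-1}/k$ with $k=\dim N$, for which $|a|_h=k^{-1/2}$. When $h$ is multiplied by a constant, we divide $a$ by the same constant. This affects neither (HN,$\delta$) nor the equation $\nabla\dd\iota(a)=0$.

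\section{Main results}\label{sec:main}

\subsection{A general embedding result}

\begin{theo}[Embedding in a simple manifold]\label{main}
For every $\e>0$ there exists $\delta>0$ with the following property. Let $(N,h,a)$ satisfy \textup{(HN,$\delta$)}. Then, for every large enough $d$, there exist a $d$-dimensional manifold $(\M,g)$ satisfying \textup{(HS,$\e$)}, a constant $\lambda>0$ and an embedding $\iota$ of $N$ in the interior of $\M$ such that
\[
\iota^*g=\lambda^2h\qquad\text{and}\qquad\nabla\dd\iota(a)=0 .
\]
\end{theo}

The last equation means that $\iota$ sends every martingale of $N$ whose covariance is proportional to $a$ to a martingale of $\M$.

\subsection{Applications}\label{sub:appl}

\subsubsection{Simple manifolds without Lyapunov functions}

\begin{theo}[No strictly convex function]\label{noconvex}
For every $\e>0$ there exists $k_0$ such that the following statements hold.
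\begin{enumerate}
\item Every closed Riemannian manifold of dimension $k\geqslant k_0$ is, after rescaling, isometric to a minimal submanifold of the interior of a manifold $\M$ satisfying \textup{(HS,$\e$)}.
\item Such a manifold $\M$ has no strictly convex function. It carries a martingale, indexed by $[0,\infty)$, which almost surely does not converge.
\item For every large enough $d$, there is a nonempty open set, in the $C^\infty$ topology, of simple metrics on the closed ball of $\R^d$ which have no strictly convex function.
\end{enumerate}
\end{theo}

\begin{rema}
The constant $\pi/2$ is optimal. Suppose that $\M$ is simple, with curvature at most $1$ and diameter smaller than $\pi/2$. By Hessian comparison, $-\cos\dist(o,\cdot)$ is then strictly convex for every $o\in\M$. The classical obstruction, the closed hemisphere, has diameter $\pi$ and contains closed geodesics.
\end{rema}

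\subsubsection{Failure of the a priori estimate}

Taking a flat torus in Theorem \ref{noconvex} gives the solutions $Y_t=\iota(rW_t)$, $r>0$, whose BMO norms tend to infinity with $r$. So no estimate holds uniformly over the terminal conditions with values in $\M$. The next result shows that the estimate can fail for one fixed smooth terminal condition.

\begin{theo}[Blow-up in a simple manifold]\label{blowup}
Let $\e>0$ and $T>0$. For every large enough $k$, there exist a manifold $\M$ satisfying \textup{(HS,$\e$)} and a smooth map $\mathcal G:\R^k\to\M$, with bounded derivatives of all orders, such that the following statements hold for $\xi=\mathcal G(W_T)$ and the generator \eqref{gen}.
\begin{enumerate}
\item The BSDE \eqref{bsde} has an $\M$-valued solution on $(0,T]$ with $|Z_t|\leqslant c_1t^{-1/2}$ and $\E|Z_t|^2=c_2/t$, for some $c_1,c_2>0$. Almost surely, $Y_t$ has no limit as $t\downarrow0$.
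\item The solutions of \eqref{trunc} satisfy $\|\,|Z^M|\star W\|_{BMO}^2\geqslant c_2\log(M^2T/c_1^2)$ for all large $M$.
\item The BSDE \eqref{bsde} has no solution on $[0,T]$ with bounded $Z$.
\item The harmonic map heat flow $\partial_tu=\frac12\Delta u+f(u,Du)$ started from $\mathcal G$ has a smooth $\M$-valued solution on $[0,T)$ with $|Du(t,0)|=c_3(T-t)^{-1/2}$, for some $c_3>0$.
\end{enumerate}
\end{theo}

\begin{rema}
This terminal condition has a bounded Malliavin derivative. Thus the convex function in \cite[Theorem 2.4]{HR} cannot be replaced by uniqueness of geodesics, even with the curvature and diameter bounds of (HS,$\e$).
\end{rema}

\subsubsection{Closed manifolds without conjugate points}

Chen, Erchenko and Gogolev \cite{CEG} proved that every simple manifold embeds isometrically, with codimension zero, in a closed manifold whose geodesic flow is Anosov. Such a manifold has no conjugate points \cite{Kli}. Since $\M$ is a ball, it lifts to the universal cover, and our theorems give the following consequence at once.

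\begin{coro}
There exist closed Anosov manifolds whose universal cover contains a minimal round sphere, and therefore has no strictly convex function. There exist closed Anosov manifolds for which the harmonic map heat flow from some $\R^k$ blows up in finite time, starting from a smooth Lipschitz map.
\end{coro}

Neither phenomenon is possible in nonpositive curvature.

\begin{rema}
Let us say what is not proved here. The dimension $d$ is very large, and we do not know whether a simple manifold of dimension three always has a strictly convex function. Theorem \ref{blowup} does not exclude solutions with unbounded $Z$ which differ from the one in (i). Finally, we do not claim that our manifolds fail to be boundary rigid.
\end{rema}

\section{Generalities about submanifolds of the orthant}\label{sec:tools}

In this section and the next one, $(N,h,a)$ satisfies (HN,$\delta$) with $0<\delta\leqslant1$. We use the convex function
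\[
\varphi(s)=\sqrt{1+(s-1)^2}-1,\qquad s\in\R,
\]
which satisfies
\begin{equation}\label{phi}
0\leqslant\varphi(s)\leqslant\min\big(|s-1|,(s-1)^2\big),\qquad|\varphi'|\leqslant1,\qquad\varphi'(1)=0,\qquad\varphi'(0)=-1/\sqrt2 .
\end{equation}

\subsection{Embedding in a cube}

\begin{lem}\label{cube}
After multiplying $h$ by a constant, we can view $N$ as a Riemannian submanifold of a cube $Q=(-\pi/8,\pi/8)^n$, in such a way that the value $\eta(\theta)\in\R^n$ of its second fundamental form on $a(\theta)$ satisfies
\begin{equation}\label{eta}
|\eta(\theta)|\leqslant\delta,\qquad|\eta(\theta)\cdot(\theta'-\theta)|\leqslant\delta|\theta'-\theta|^2,\qquad\theta,\theta'\in N .
\end{equation}
\end{lem}

\begin{proof}
By Nash's theorem \cite{Nash}, $N$ embeds isometrically in a Euclidean space. The field $\eta$ is smooth and normal to $N$. By Taylor's formula and compactness, \eqref{eta} holds with some finite constant $c$ in place of $\delta$. A dilation by $\lambda$ divides $\eta$ by $\lambda$, and so turns the two constants into $c/\lambda$ and $c/\lambda^2$. We take $\lambda$ large. We then apply the linear isometry $\theta\mapsto L^{-1/2}(\theta,\dots,\theta)$, with $L$ copies of $\theta$. It preserves \eqref{eta}, and it sends $N$ into the cube when $L$ is large.
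\end{proof}

From now on $a(\theta)$ is seen as a symmetric $n\times n$ matrix $(a_{jl})$, with trace $1$ and $\sum a_{jl}^2\leqslant\delta^2$.

\subsection{Estimates for the product embedding}

\begin{prop}\label{orthant}
For every large enough $d$, after multiplying $h$ by a constant, we can view $N$ as a Riemannian submanifold of $\Sp_+\subset\R^{d+1}$ with the following property. Let $H(p)\in T_p\Sp$ be the value on $a(p)$ of the second fundamental form of $N$ in $\Sp$. Then, for all $p,q\in N$,
\begin{align}
|H(p)|&\leqslant2\delta,\label{e1}\\
|H(p)\cdot(q-p)|&\leqslant C_0\,\delta\,|q-p|^2,\label{e2}\\
\Big(\sum_ip_i^2\,\varphi(q_i/p_i)^2\Big)^{1/2}&\leqslant C_0\,|q-p|^2 .\label{e3}
\end{align}
\end{prop}

\begin{proof}
\textbf{Step 1 -- The embedding.}
We start from Lemma \ref{cube}. We index the coordinates of $\R^{2^n}$ by $\omega\in\{-1,1\}^n$ and set
\[
\Phi_\omega(\theta)=\prod_{j=1}^n\cos\Big(\frac\pi4-\omega_j\theta_j\Big),\qquad\theta\in Q .
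\]
These numbers are positive and their squares sum to $1$. Fix $\theta$ and write $p=\Phi(\theta)$. Let $\E_\theta$ be the expectation for the product probability $(p_\omega^2)_\omega$, and let $\|\cdot\|_r$ be the corresponding $L^r$ norms. The variables
\[
X_j(\omega)=\omega_j\tan\Big(\frac\pi4-\omega_j\theta_j\Big)
\]
are independent, with $\E_\theta X_j=0$, $\E_\theta X_j^2=1$ and $|X_j|\leqslant3$. Products being taken coordinate by coordinate, we have at the point $\theta$
\[
\partial_j\Phi=X_j\,p,\qquad\partial_j^2\Phi=-p,\qquad\partial_j\partial_l\Phi=X_jX_l\,p\quad(j\neq l).
\]
In particular $\partial_j\Phi\cdot\partial_l\Phi=\E_\theta[X_jX_l]$, so $\Phi$ is an isometric immersion.

Let $\theta'=\theta+u\in Q$ and $q=\Phi(\theta')$. Then $|u_j|<\pi/4$. Put $t_j=\tan u_j$ and $\gamma=\prod_j\cos u_j$. The addition formula gives
\[
q=R\,p,\qquad R=\gamma\prod_{j=1}^n(1+t_jX_j).
\]
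Hence $\E_\theta R=\gamma$ and $\E_\theta R^2=1$. Since $1-|u|^2/2\leqslant\gamma\leqslant e^{-|u|^2/2}$, we get
\begin{equation}\label{sep}
|q-p|^2=\|R-1\|_2^2=2(1-\gamma)\geqslant\tfrac12\min(|u|^2,1).
\end{equation}
So $\Phi$ is injective, and we identify $N$ with $\Phi(N)$.

\smallskip\noindent\textbf{Step 2 -- Control of $H$.}
Let $\theta(\cdot)$ be a geodesic of $N$ with velocity $v$. The covariant acceleration of $\Phi\circ\theta$ in the sphere is
\[
(\Phi\circ\theta)''+|v|^2p=\Big(\sum_{j\neq l}v_jv_lX_jX_l+\sum_j\theta_j''X_j\Big)p .
\]
Therefore
\[
H(p)=\beta\,p,\qquad\beta=\sum_{j\neq l}a_{jl}X_jX_l+\sum_j\eta_jX_j .
\]
By independence, $\E_\theta\beta=0$ and
\[
|H(p)|^2=\E_\theta\beta^2=2\sum_{j\neq l}a_{jl}^2+|\eta|^2\leqslant3\delta^2 .
\]
This proves \eqref{e1}. Independence also gives
\[
H(p)\cdot(q-p)=\E_\theta[\beta R]=\gamma\Big(\sum_{j\neq l}a_{jl}t_jt_l+\sum_j\eta_jt_j\Big).
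\]
We have $|t_j|\leqslant2|u_j|$ and $|t_j-u_j|\leqslant u_j^2$. The first sum is thus at most $4\delta|u|^2$ in absolute value. By \eqref{eta}, the second one is at most $|\eta\cdot u|+|\eta|\,|u|^2\leqslant2\delta|u|^2$. On the other hand $|\E_\theta[\beta R]|\leqslant\|\beta\|_2\leqslant2\delta$. Altogether
\[
|H(p)\cdot(q-p)|\leqslant6\delta\min(|u|^2,1),
\]
and \eqref{e2} follows from \eqref{sep}.

\smallskip\noindent\textbf{Step 3 -- Control of the ratio $q/p$.}
The left-hand side of \eqref{e3} is $\|\varphi(R)\|_2$. By \eqref{phi} it is at most $\|R-1\|_2\leqslant\sqrt2$, which is enough when $|u|\geqslant1$.

Assume that $|u|\leqslant1$, and consider the martingale $R_j=\prod_{l\leqslant j}(1+t_lX_l)$, with $R_0=1$. Since $|t_l|\leqslant1$ and $|X_l|\leqslant3$, we have $\E_\theta(1+t_lX_l)^4\leqslant1+27t_l^2$. Hence $\|R_j\|_4\leqslant C$ for all $j$. The inequalities of Burkholder and Minkowski yield
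\[
\|R_n-1\|_4^2\leqslant C\sum_j\|R_{j-1}t_jX_j\|_4^2\leqslant C|u|^2 .
\]
As $R=\gamma R_n$ and $0\leqslant1-\gamma\leqslant|u|^2/2$, it follows that $\|R-1\|_4\leqslant C|u|$. By \eqref{phi}, $\|\varphi(R)\|_2\leqslant\|R-1\|_4^2\leqslant C|u|^2$. Together with \eqref{sep}, this proves \eqref{e3}.

\smallskip\noindent\textbf{Step 4 -- Larger dimensions.}
So far $d+1=2^n$. To increase $d$, we replace one coordinate $x_i$ by $r$ coordinates equal to $x_i/\sqrt r$. This linear isometry maps the sphere onto a totally geodesic subsphere. It preserves the positivity of the coordinates and all the quantities in \eqref{e1}--\eqref{e3}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We fix $N\subset\Sp_+$ and $H$ as in Proposition \ref{orthant}.

\subsection{The conformal factor}

The next proposition is the central point of the proof.

\begin{prop}\label{factor}
There exists $\psi\in C^\infty(\R^{d+1})$ such that
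\begin{enumerate}
\item $|\psi|\leqslant C_2\delta$, $|D\psi|\leqslant C_2\delta$ and $D^2\psi\geqslant-C_2\delta\,I$ on $\Sp$;
\item $\psi=0$ and $D\psi=H$ on $N$;
\item $\partial_i\psi(x)<0$ whenever $x\in\Sp$ and $x_i=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1 -- One function for each point of $N$.}
Let
\[
\chi(s)=\frac{(s^2-1)^2}{1+s^2}=s^2-3+\frac4{1+s^2}.
\]
We have $\chi(1)=\chi'(1)=\chi'(0)=0$ and $|\chi''|\leqslant6$, and $\chi(s)\geqslant(s-1)^2$ for $s\geqslant0$. For $p\in N$, put
\[
G_i(p)=\big(H_i(p)^2+\delta^2p_i^2\big)^{1/2}.
\]
This is a smooth function of $p$, with $G_i>|H_i|$ and $|G|\leqslant3\delta$. With $C_1=7C_0+1$, we define on $N\times\R^{d+1}$ the smooth function
\[
\Psi(p,x)=H(p)\cdot(x-p)+2\sum_iG_i(p)\,p_i\,\varphi\Big(\frac{x_i}{p_i}\Big)-C_1\delta\sum_ip_i^2\,\chi\Big(\frac{x_i}{p_i}\Big).
\]
Its derivatives in $x$ are
\begin{equation}\label{dPsi}
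\partial_i\Psi(p,x)=H_i(p)+2G_i(p)\,\varphi'\Big(\frac{x_i}{p_i}\Big)-C_1\delta\,p_i\,\chi'\Big(\frac{x_i}{p_i}\Big).
\end{equation}
We record four properties of $\Psi$. First,
\begin{equation}\label{P1}
\Psi(p,p)=0,\qquad D_x\Psi(p,p)=H(p).
\end{equation}

Secondly, $|p_i\chi'(x_i/p_i)|\leqslant6|x_i-p_i|$, so \eqref{dPsi} gives $|D_x\Psi|\leqslant8\delta+6C_1\delta|x-p|$. The matrix $D_x^2\Psi$ is diagonal, and $\varphi$ is convex. Consequently
\begin{equation}\label{P2}
|\Psi|\leqslant C\delta,\qquad|D_x\Psi|\leqslant C\delta,\qquad D_x^2\Psi\geqslant-6C_1\delta\,I\qquad\text{for }|x|\leqslant2 .
\end{equation}

Thirdly, when $x_i=0$, \eqref{dPsi} equals $H_i-\sqrt2\,G_i<0$. It depends only on $(p,x_i)$, and $N$ is compact. So there exists $\sigma\in(0,1)$ such that, for all $i$ and $p$,
\begin{equation}\label{P3}
\partial_i\Psi(p,x)\leqslant-\sigma\qquad\text{for }|x_i|\leqslant\sigma .
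\end{equation}

Finally, let $x=q\in N$. The first term of $\Psi$ is at most $C_0\delta|q-p|^2$ by \eqref{e2}. The second one is at most $6C_0\delta|q-p|^2$ by the Cauchy--Schwarz inequality and \eqref{e3}. The third one is at most $-C_1\delta|q-p|^2$, because the coordinates of $q$ are positive. Hence
\begin{equation}\label{P4}
\Psi(p,q)\leqslant-\delta|q-p|^2,\qquad p,q\in N .
\end{equation}

\smallskip\noindent\textbf{Step 2 -- The maximum.}
Let $\psi_0(x)=\max_{p\in N}\Psi(p,x)$. By \eqref{P2}, on the ball of radius $2$, the function $\psi_0$ is bounded by $C\delta$ and is $C\delta$-Lipschitz, and $\psi_0+3C_1\delta|x|^2$ is convex. By \eqref{P3}, $\psi_0+\sigma x_i$ is nonincreasing in $x_i$ on the slab $\{|x_i|\leqslant\sigma\}$.

Let $q\in N$. By \eqref{P1} and \eqref{P4}, the function $\Psi(\cdot,q)$ attains its maximum on $N$ only at $q$, and this maximum is nondegenerate. By compactness and the implicit function theorem, for $x$ in an open neighbourhood $U$ of $N$ in $\R^{d+1}$ the maximizer is unique and depends smoothly on $x$. So $\psi_0$ is smooth on $U$. We shrink $U$ so that it meets no coordinate hyperplane. The nonnegative function $\psi_0-\Psi(q,\cdot)$ vanishes at $q$, whence
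\[
\psi_0(q)=0,\qquad D\psi_0(q)=H(q).
\]

\smallskip\noindent\textbf{Step 3 -- Smoothing.}
Let $\psi_\tau$ be the convolution of $\psi_0$ with a smooth probability density supported in the ball of radius $\tau<\sigma$. By Step 2, $\psi_\tau$ satisfies (i) with an absolute constant, and it satisfies (iii). Choose $\zeta\in C_c^\infty(U)$ equal to $1$ near $N$, and set
\[
\psi=\psi_\tau+\zeta\,(\psi_0-\psi_\tau).
\]
This function is smooth. It equals $\psi_0$ near $N$ and $\psi_\tau$ outside $U$, which gives (ii) and (iii). Since $\psi_0$ is smooth on $U$, the term $\zeta(\psi_0-\psi_\tau)$ tends to $0$ in $C^2$ as $\tau\to0$. We choose $\tau$ so that its $C^2$ norm is at most $\delta$, and (i) follows.
\end{proof}

\subsection{The simple manifold}

We are now able to prove Theorem \ref{main}. Put
\[
\kappa=e^{2C_2\delta}(1+4C_2\delta),\qquad\ell=e^{C_2\delta}\,\frac\pi2 .
\]
We choose $\delta$, depending only on $\e$, so small that
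\begin{equation}\label{choice}
C_2\delta\leqslant\frac12,\qquad\ell<2<\frac\pi{\sqrt\kappa},\qquad\sqrt\kappa\,\ell\leqslant\frac\pi2+\e .
\end{equation}
On $\Sp$ we consider the metrics $g_s=e^{2s\psi}g_0$, $0\leqslant s\leqslant1$.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1 -- Curvature.}
By \eqref{sphess} and Proposition \ref{factor}(i), $\Hess_{g_0}\psi\geqslant-2C_2\delta\,g_0$. By \eqref{curv}, every $g_s$ has sectional curvature at most $\kappa$.

\smallskip\noindent\textbf{Step 2 -- The domain.}
On the open positive orthant of $\R^{d+1}$, the function
\[
\Theta(x)=\Big(\sum_i\frac1{x_i}\Big)^{-1}
\]
is concave and homogeneous of degree one, with $\partial_i\Theta=\Theta^2/x_i^2$. By \eqref{sphess},
\begin{equation}\label{concave}
\Hess_{g_0}\Theta\leqslant-\Theta\,g_0\qquad\text{on }\Sp_+ .
\end{equation}
For $0<c<\min_N\Theta$, we define
\[
\M=\{x\in\Sp_+:\Theta(x)\geqslant c\}.
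\]
This set is compact, since $x_i\geqslant\Theta(x)$, and its interior contains $N$. By \eqref{concave}, the only critical point of $\Theta$ on the convex set $\Sp_+$ is its maximum. So $\M$ has a smooth boundary. It is the trace on $\Sp$ of the convex cone $\{\Theta(x)\geqslant c|x|\}$. Any two points of $\M$ are therefore joined in $\M$ by an arc of a great circle, of length less than $\pi/2$. In particular $\M$ is connected, and the diameter of $(\M,g_s)$ is at most $\ell$.

\smallskip\noindent\textbf{Step 3 -- Convexity of the boundary.}
By Proposition \ref{factor}(iii) and compactness, there exists $\sigma'>0$ such that $\partial_i\psi(x)<0$ for $x\in\Sp$ and $|x_i|\leqslant\sigma'$. Let $x\in\partial\M$, and let $v$ be a $g_0$-unit vector tangent to $\partial\M$ at $x$. Since $\dd\Theta(v)=0$, formula \eqref{conn} gives
\[
\Hess_{g_s}\Theta(v,v)=\Hess_{g_0}\Theta(v,v)+s\,g_0(\nabla\psi,\nabla\Theta),
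\]
where
\[
g_0(\nabla\psi,\nabla\Theta)=\sum_i\frac{c^2}{x_i^2}\,\partial_i\psi-c\,x\cdot D\psi .
\]
The terms of the sum with $x_i\leqslant\sigma'$ are negative. Using $|D\psi|\leqslant1/2$ for the other terms, together with \eqref{concave}, we obtain
\[
\Hess_{g_s}\Theta(v,v)\leqslant-\frac c2+\frac{(d+1)\,c^2}{2\sigma'^2}.
\]
We fix $c$ so small that the right-hand side is negative. Then $\partial\M$ is strictly convex for every $g_s$.

\smallskip\noindent\textbf{Step 4 -- Simplicity.}
Let $J$ be the set of those $s\in[0,1]$ for which $\M$ contains no $g_s$-geodesic of length $2$. It contains $0$, because two points of $\Sp_+$ have a positive scalar product while $\cos2<0$. Its complement is closed, by compactness of $\M$ and continuous dependence of geodesics on the metric.

Let $s\in J$. All geodesics of $(\M,g_s)$ are shorter than $2<\pi/\sqrt\kappa$. By Step 1 and Rauch's comparison theorem they have no conjugate points, so $(\M,g_s)$ is simple. By Proposition \ref{simple} they are minimizing, and so they have length at most $\ell$.

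It follows that $J$ is closed. Indeed, suppose that $s$ is a limit of points of $J$ and that $\M$ contains a $g_s$-geodesic of length $2$. By strict convexity, this geodesic can meet $\partial\M$ only at its endpoints. It thus has a subarc of length greater than $\ell$ in the interior of $\M$. Such an arc persists for all nearby values of $s$, which contradicts the previous paragraph.

Hence $J=[0,1]$, and $(\M,g_1)$ is simple. By \eqref{choice}, the metric $g=\kappa g_1$ satisfies (HS,$\e$).

\smallskip\noindent\textbf{Step 5 -- The second fundamental form.}
Let $\iota$ be the inclusion of $N$ in $\M$. Since $\psi=0$ on $N$, the metrics $g_1$ and $g_0$ induce the same metric on $N$. So $\iota^*g$ is a constant multiple of $h$. Moreover $\dd\psi$ vanishes on $TN$, and $\nabla\psi=H$ on $N$. By \eqref{conn}, passing from $g_0$ to $g_1$ subtracts $g_0(u,v)H$ from the second fundamental form $\nabla\dd\iota(u,v)$. As $a$ has trace one, we get $\nabla\dd\iota(a)=H-H=0$. The constant factor $\kappa$ does not change the connection, and the proof is complete.
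\end{proof}

\section{Proofs of the results of Section \ref{sub:appl}}\label{sec:appl}

In this section, $\delta$ is the number associated with $\e$ by Theorem \ref{main}.

\subsection{Proof of Theorem \ref{noconvex}}

\begin{proof}
Let $k_0\geqslant\delta^{-2}$. For $\dim N=k\geqslant k_0$, Theorem \ref{main} applies with $a=h^{-1}/k$. The equation $\nabla\dd\iota(a)=0$ then says that $\iota$ is minimal. This proves (i).

For $F\in C^2(\M)$, minimality gives
\[
\Delta_h(F\circ\iota)=\tr_h\big(\iota^*\Hess_gF\big).
\]
The left-hand side is nonpositive at a maximum of $F\circ\iota$, so $F$ is not strictly convex. By It\^o's formula, the same identity shows that $\iota(B)$ is a martingale of $\M$ when $B$ is a Brownian motion of $N$. Since $B$ is recurrent, $\iota(B)$ almost surely does not converge. This proves (ii).

For (iii), we fix one such $N$, which can be embedded in this way in every large dimension $d$. Let $\vartheta$ be a smooth function on $\M$ equal to $\frac12\dist(\cdot,N)^2$ near $N$. The submanifold $N$ is still minimal for the metric $e^{2t\vartheta}g$. The second variation of its volume along a normal field $V$ is increased by $kt\int_N|V|^2$. In other words, its Jacobi operator is shifted by the constant $kt$. This operator has discrete spectrum. So we can choose a small $t$ for which it is invertible and the metric is still simple. By the implicit function theorem, a closed minimal submanifold with invertible Jacobi operator persists under all small smooth perturbations of the metric \cite{Whi}. The perturbed metrics are simple by Proposition \ref{simple}, and they have no strictly convex function by the argument given for (ii).
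\end{proof}

\subsection{Proof of Theorem \ref{blowup}}

We first build an explicit self-similar solution with values in an auxiliary manifold. For a map $v$ from $\R^k$ to a Riemannian manifold, $\tau(v)$ denotes its tension field. For the target $\M$ we have $\tau(v)=\Delta v+2f(v,Dv)$.

\begin{lem}\label{shrinker}
Let $k\geqslant5$, and set
\[
v(t,x)=\frac x{\sqrt{t+|x|^2}},\qquad t>0,\ x\in\R^k .
\]
There exist a metric $h$ and a field $a$ on the sphere $N=\R^k\cup\{\infty\}$, satisfying \textup{(HN,$6/\sqrt k$)}, such that $\partial_tv+\frac12\tau(v)=0$ and such that $\sum_l\partial_lv\otimes\partial_lv$ is everywhere a multiple of $a(v)$.
\end{lem}

\begin{proof}
\textbf{Step 1 -- The metric.}
For $y\in\R^k$ we write $s=|y|$ and $\mu=s^2$. Let
\[
b(\mu)=1-\frac\mu2-\frac{2\mu-\mu^2}{k-1},
\]
so that $1/4\leqslant b\leqslant1$ on $[0,1]$. The formula
\[
h=b(\mu)\,|\dd y|^2+\Big(\frac12+\frac{2-\mu}{k-1}\Big)(y\cdot\dd y)^2
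\]
defines a smooth metric near the closed unit ball. We keep it on a neighbourhood of this ball and extend it arbitrarily to $N$. In polar coordinates it reads $\dd s^2+B(s^2)\,\dd\omega^2$, where $B(\mu)=\mu\,b(\mu)$ and
\begin{equation}\label{Bprime}
B'(\mu)=1-\mu-\frac{4\mu-3\mu^2}{k-1}.
\end{equation}

\smallskip\noindent\textbf{Step 2 -- The equation.}
We have $v(t,x)=w(x/\sqrt t)$ with $w=v(1,\cdot)$. So the equation to be checked is $\tau(w)=x\cdot Dw$. The map $w$ is equivariant, with profile $s(r)=r/\sqrt{1+r^2}$, where $r=|x|$. For $r>0$ the equation therefore reads
\[
s''+\frac{k-1}r\,s'-\frac{k-1}{r^2}\,s\,B'(s^2)=r\,s'.
\]
With $\mu=s^2$, we compute
\[
s''=-3s(1-\mu)^2,\qquad\frac{s'}r=\frac{(1-\mu)^2}s,\qquad\frac1{r^2}=\frac{1-\mu}\mu,\qquad r\,s'=s(1-\mu).
\]
After multiplication by $s/(1-\mu)$, the equation becomes
\[
-3\mu(1-\mu)+(k-1)(1-\mu)-(k-1)B'(\mu)=\mu,
\]
which is \eqref{Bprime}. It holds at $x=0$ by continuity.

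\smallskip\noindent\textbf{Step 3 -- The covariance.}
Since $Dv=(t+|x|^2)^{-1/2}(I-v\otimes v)$, we have
\[
\sum_l\partial_lv\otimes\partial_lv=\frac{a_0(v)}{t+|x|^2},\qquad a_0(y)=(I-y\otimes y)^2 .
\]
The field $a_0$ is smooth and nonnegative. With respect to $h$, it has the eigenvalue $(1-\mu)^2$ in the radial direction and the eigenvalue $b(\mu)$ in the other $k-1$ directions. On the closed unit ball, this gives $|a_0|_h\leqslant\sqrt k$ and $\tr_ha_0\geqslant(k-1)/4\geqslant k/5$. Hence $|a_0|_h/\tr_ha_0\leqslant6/\sqrt k$ on a neighbourhood of the ball. Let $\zeta$ be a smooth function with values in $[0,1]$, supported in this neighbourhood and equal to $1$ on the ball. The field
\[
a=\zeta\,\frac{a_0}{\tr_ha_0}+(1-\zeta)\,\frac{h^{-1}}k
\]
has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
Let $k\geqslant\max(5,36\delta^{-2})$. We apply Theorem \ref{main} to the triple $(N,h,a)$ of Lemma \ref{shrinker}, and we set $V=\iota\circ v$. The composition formula for tension fields gives
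\[
\tau(V)=\dd\iota\big(\tau(v)\big)+\nabla\dd\iota\Big(\sum_l\partial_lv\otimes\partial_lv\Big)=\dd\iota\big(\tau(v)\big).
\]
Consequently
\begin{equation}\label{pde}
\partial_tV+\frac12\Delta V+f(V,DV)=0\qquad\text{on }(0,\infty)\times\R^k .
\end{equation}
We have $V(t,x)=\Lambda(x/\sqrt t)$, where $\Lambda=\iota\circ w$ is an injective immersion. All the derivatives of $\Lambda$ are bounded, because those of $w$ are bounded and $\iota$ is smooth on the closed unit ball. We take $\mathcal G=V(T,\cdot)$. Then $u(t,\cdot)=V(T-t,\cdot)$ proves (iv), with $c_3=|D\Lambda(0)|$.

By It\^o's formula and \eqref{pde}, the processes
\[
Y_t=\Lambda\big(W_t/\sqrt t\big),\qquad Z_t=t^{-1/2}\,D\Lambda\big(W_t/\sqrt t\big)
\]
solve \eqref{bsde} on $(0,T]$. The estimates in (i) hold with $c_1=\sup|D\Lambda|$ and $c_2=\E|D\Lambda(W_1)|^2$. By Blumenthal's zero--one law, $Y_t$ either almost surely has no limit at $0$, or converges almost surely to a constant. The second case is impossible, since the law of $Y_t$ does not depend on $t$ and is not a Dirac mass. This proves (i).

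Let $M$ be so large that $t_M=c_1^2/M^2<T$. On $[t_M,T]$ we have $|Z|\leqslant M$, so $(Y,Z)$ solves \eqref{trunc} on this interval. By uniqueness for Lipschitz BSDEs, it coincides there with $(Y^M,Z^M)$. Therefore
\[
\|\,|Z^M|\star W\|_{BMO}^2\geqslant\E\int_{t_M}^T|Z_t|^2\,\dd t=c_2\log\frac{M^2T}{c_1^2},
\]
which is (ii). Finally, a solution on $[0,T]$ with bounded $Z$ would be equal to $(Y^M,Z^M)$ for all large $M$. This contradicts (ii) and proves (iii).
\end{proof}

\end{document}
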